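\documentclass{amsart}

\usepackage{amssymb}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem*{GLthm}{Theorem (Gomez Lopez)}
\newtheorem*{mainthm}{Theorem}
\newtheorem*{maincor}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}
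\newcommand{\MT}{\mathbf{MT}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{The characteristic classes of PL bundles in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The classifying space of the four-dimensional PL cobordism category is governed by the space $BPL(4)$, whose cohomology is largely unknown. We show that, at every prime, the cohomology of $BSO(4)$ is a retract of the cohomology of $BSPL(4)$ as an algebra over the Steenrod algebra, compatibly with all characteristic classes of spherical fibrations. For topological bundles this fails at every prime $p\geq 5$. We thus obtain odd torsion obstructions to the existence of PL structures, a phenomenon which occurs in no other fiber dimension. The proof uses families of $SU(3)$ instantons for measurable conformal structures.
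\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background and main result}

This paper is about the characteristic classes which enter the case $d=4$ of the following theorem, proved in \cite{GL1} and \cite{GL2}.

\begin{GLthm}
The classifying space $B\mathsf{Cob}_d^{\mathrm{PL}}$ of the PL cobordism category is weakly equivalent to $\Omega^{\infty-1}\MT PL(d)$.
\end{GLthm}

Here $\MT PL(d)$ is the Thom spectrum of the inverse of the universal bundle over $BPL(d)$. The smooth version of this theorem \cite{GMTW} leads to computations because one knows the cohomology of $BO(d)$ and the action of the Steenrod algebra on it. To make the same use of the PL version, one needs to understand $BPL(d)$.

For $d\leq 3$ this space is equivalent to $BO(d)$. For $d\geq 5$ it agrees with $BTop(d)$ away from the prime $2$, and it can be studied with the tools of high-dimensional topology. Neither description is available for $d=4$. By smoothing theory \cite{BL}, the space $\Omega^4_0(PL(4)/O(4))$ classifies smooth bundles of $4$-discs with trivialized boundary, and Watanabe's disproof of the four-dimensional Smale conjecture \cite{Wa} shows that it is not contractible. So PL $\R^4$-bundles need not be linear. We prove that a cohomological form of linearity nevertheless holds.

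Let $BSG(4)$ be the classifying space for oriented fibrations with fiber $S^3$, and consider the forgetful maps
\[
BSO(4)\stackrel{j}{\longrightarrow} BSPL(4)\stackrel{J}{\longrightarrow} BSG(4).
\]

\begin{mainthm}
\mbox{}
\begin{itemize}
\item[(i)] A cohomology class of $BSG(4)$, with any coefficients, which vanishes on $BSO(4)$ also vanishes on every oriented PL $\R^4$-bundle over a finite complex.
\item[(ii)] For every prime $p$ there is a homomorphism of algebras over the Steenrod algebra
\[
\lambda: H^*(BSO(4);\F_p)\longrightarrow H^*(BSPL(4);\F_p)
\]
such that $j^*\lambda=\mathrm{Id}$ and $\lambda j^*J^*=J^*$.
\end{itemize}
\end{mainthm}

These are the conclusions one would draw from a retraction of $BSPL(4)$ onto $BSO(4)$ over $BSG(4)$. We do not construct such a map of spaces, and we do not know whether one exists.

To give a sample of what the theorem says, let $p\geq 5$. Then $\lambda$ sends the Pontryagin class $p_1$ and the Euler class $e$ to the classes of the same names. Define the polynomial $f_p$ by $f_p(x^2+y^2,xy)=x^{p-1}+y^{p-1}$, and define the Wu class $q_1$ by applying $P^1$ to the Thom class. Then every oriented PL $\R^4$-bundle satisfies
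\begin{equation}\label{sample}
q_1=f_p(p_1,e),\qquad P^1(p_1\pm 2e)=2(p_1\pm 2e)^{(p+1)/2}.
\end{equation}
A construction of Galatius and Randal-Williams \cite{GRW} gives topological bundles which violate (\ref{sample}). This has the following consequences.

\begin{maincor}
Let $p\geq 5$ be a prime.
\begin{itemize}
\item[(i)] Part (ii) of the theorem is false if $BSPL(4)$ is replaced by $BSTop(4)$.
\item[(ii)] There is a topological $\R^4$-bundle over the lens space $S^{2p-1}/C_p$ which has no PL structure, although its sum with a trivial line bundle has one.
\item[(iii)] The map $\Omega^{\infty-1}\MT PL(d)\to\Omega^{\infty-1}\MT Top(d)$ is an isomorphism on $p$-local homotopy groups if and only if $d\neq 4$.
\end{itemize}
\end{maincor}

The target in (iii) is the classifying space of the topological cobordism category \cite{GLK}, \cite{GL2}. The obstruction in (ii) cannot be seen rationally or at the prime $2$.

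\subsection{Outline of the argument}

An oriented Euclidean vector space of dimension four can be recovered from gauge theory on its one-point compactification. Take the $SU(2)$ instanton of charge one with center $0$ and scale $1$. The vector space is then the space of quaternionic linear maps between the fibers of the instanton bundle at $0$ and at $\infty$.

We imitate this for a PL $\R^4$-bundle $\xi$ over a closed manifold $B$. We compactify $\xi$ to a bundle of PL $4$-spheres. These carry bounded measurable conformal structures, which is enough to write down the instanton equation. The solutions are no longer unique, but their algebraic count is still one. This gives a manifold $Y$, a map $\pi:Y\to B$, a vector bundle $V$ over $Y$ which is fiber homotopy equivalent to $\pi^*\xi$, and a transfer
\begin{equation}\label{introtransfer}
\tau:H^*(Y)\longrightarrow H^*(B),\qquad \tau\pi^*=\mathrm{Id}.
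\end{equation}
Part (i) of the theorem follows, and so does part (ii) for $p=2,3$.

For larger primes we must compare $p_1(V)$ with $p_1(\xi)$. Their difference is six times the second Chern class of an index bundle $w$ of rank zero. To control $w$, we view $SU(2)$ instantons as reducible $SU(3)$ instantons. The virtual normal bundle of the reducible locus is $w$, and the irreducible instantons form a null-bordism of its projectivization. Stokes' theorem then gives
\begin{equation}\label{introrelation}
\tau(c_i(w)\,\alpha)=0\qquad (i\geq 1)
\end{equation}
for all $\alpha$ in a subalgebra which is large enough to finish the proof.

The main technical point is that a PL isotopy moves the faces along which its derivative jumps. It therefore acts on function spaces continuously in the strong operator topology, but not in norm. In \S\ref{sec2} we set up Fredholm theory in this generality. In \S\ref{sec3} we prove compactness and construct a finite-dimensional model for the moduli space. We obtain (\ref{introtransfer}) in \S\ref{sec4} and (\ref{introrelation}) in \S\ref{sec5}.

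\subsection{Related work}

Weiss \cite{We} discovered that the relations among the Pontryagin classes of vector bundles can fail for topological $\R^d$-bundles. Galatius and Randal-Williams \cite{GRW} showed that they all fail in $H^*(BTop(d);\Z)\otimes\mathbb{Q}$ for $d\geq 4$, and Krannich and Kupers \cite{KK} detected the failure over spheres for $d\geq 6$. In dimension four, Watanabe \cite{Wa} found rational homotopy in $PL(4)/O(4)$, and Lin and Xie \cite{LX} showed that it survives to $Top(4)/O(4)$. The exotic diffeomorphism of $S^4$ found by Kang, Park and Taniguchi \cite{KPT} shows that $\pi_5(PL(4)/O(4))\neq 0$. All of these results exhibit non-linear behavior. Our theorem goes in the opposite direction.

Several of our methods are borrowed. Gauge theory for a measurable conformal structure is due to Donaldson and Sullivan \cite{DS}, who used it to show that not every topological $4$-manifold is quasiconformal. Lemma \ref{linear}, our function spaces, and Proposition \ref{compact} are adapted from their paper. We include proofs because we need the results for families. The use of the ends of the charge one moduli space and of the links of reducible solutions goes back to Donaldson \cite{Do}. Fintushel and Stern \cite{FS} used instantons to restrict actual group actions. The idea of enlarging a moduli problem to obtain a null-bordism appears in work of Pidstrigach and Tyurin \cite{PT}. Segre classes of index bundles play a similar role in the Seiberg--Witten theory of smooth families, developed by Baraglia and Konno \cite{BK}. Our finite-dimensional model follows the virtual neighborhoods used by Konno \cite{Ko} and the fiberwise smooth charts of Abouzaid, McLean and Smith \cite{AMS}.

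\section{Spaces of connections}\label{sec2}

\subsection{PL sphere bundles}

We shall use two classical facts from PL topology.

\begin{itemize}
\item[(a)] The simplicial group of PL homeomorphisms of the $4$-sphere which fix a point is homotopy equivalent to $PL(4)$, by passage to germs \cite{KL}. Thus a PL $\R^4$-bundle agrees, near its zero section, with a neighborhood of a section in a PL $S^4$-bundle, and the latter is unique up to isomorphism.
\item[(b)] The space $PL(4)/O(4)$ is $3$-connected \cite[Essay V, \S 5]{KS}. Hence, if the base has the homotopy type of a $4$-complex, the sphere bundle in (a) admits a fiberwise, piecewise smooth homeomorphism to the one-point compactification of a vector bundle, taking the section to the zero section.
\end{itemize}

\begin{convention}\label{conv}
Until \S\ref{final}, $B$ is a closed oriented PL manifold, and $\xi$ is an oriented PL $\R^4$-bundle whose classifying map $B\to BSPL(4)$ is $4$-connected. In particular $B$ is simply connected, $\pi_2(B)=\Z/2$ and $\pi_3(B)=0$. We write $X\to B$ for the sphere bundle of (a), $s_0$ for its section, and $s_\infty$ for a continuous section disjoint from $s_0$. The latter exists since $X-s_0$ has contractible fibers.
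\end{convention}

Every oriented PL $\R^4$-bundle over a finite complex is pulled back from such a pair $(B,\xi)$. Indeed, by (b) we can attach finitely many cells to make the classifying map $4$-connected. We then embed the complex in a Euclidean space of large dimension and let $B$ be the boundary of a regular neighborhood. The retraction from $B$ to the complex is highly connected, so it has a homotopy section.

Let $S=\R^4\cup\{\infty\}$ be the round sphere. We identify it with the boundary of a simplex by radial projection.

\begin{definition}
A continuous family $(\phi_b)$ of orientation preserving homeomorphisms of $S$ fixing $0$ is \emph{tame} if the $\phi_b$ are bi-Lipschitz, locally uniformly in $b$, and the differential $d\phi_b$ depends continuously on $b$ for the topology of convergence in measure.
\end{definition}

\begin{lemma}\label{tame}
A tame family acts strongly continuously on differential forms of class $L^q$, for $1\leq q<\infty$. Composites and inverses of tame families are tame. A fiberwise, piecewise smooth homeomorphism which preserves $0$ and the orientation is a tame family.
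\end{lemma}

\begin{proof}
The operators $\phi_b^*$ are locally uniformly bounded. So it suffices to check strong continuity on continuous forms, where it follows from bounded convergence. For functions this argument does not use the continuity of $d\phi_b$, and therefore applies also to $\phi_b^{-1}$. The second assertion now follows from the chain rule.

For the third, triangulate the source so that the projection to the base is simplicial and the homeomorphism is a smooth embedding on each simplex. This gives the bi-Lipschitz bounds. The fibers of a simplex over the points of its image are convex cells which vary continuously. Their indicator functions are thus continuous in measure, and hence so is $d\phi_b$.
\end{proof}

\subsection{Conformal structures}

Choose a finite atlas for $X$ whose transition functions are tame and uniformly bi-Lipschitz. By (b) and Lemma \ref{tame}, we may arrange that the charts which meet the $4$-skeleton $B^{(4)}$ have transition functions in $SO(4)$. Combine the round metrics of the charts with a partition of unity on $B$. This gives a measurable metric on each fiber $X_b$, which is round for $b\in B^{(4)}$. Let $\Lambda^-_b$ be its bundle of anti-self-dual $2$-forms.

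In a chart, let $\Lambda^2=\Lambda^+\oplus\Lambda^-$ be the decomposition given by the round metric. The wedge product is uniformly negative definite on $\Lambda_b^-$. Hence $\Lambda_b^-$ is the graph of a measurable bundle map $\mu_b:\Lambda^-\to\Lambda^+$, and there is a constant $k$ such that
\[
\|\mu_b\|_\infty\leq k<1
\]
for all $b$ and all charts. The function $b\mapsto\mu_b$ is continuous in measure. For any such $\mu$ we put $P_\mu\eta=\eta^+-\mu\eta^-$, so that $\Lambda_b^-=\ker P_{\mu_b}$. Adjoints such as $d^*$ will always refer to the round metric of a chart.

\begin{lemma}\label{linear}
There are constants $2<r<4$ and $C$ with the following property. If $\|\mu\|_\infty\leq k$, then
\[
L_\mu=d^*\oplus P_\mu d: W^{1,r}(\Lambda^1)\longrightarrow L^r_0\oplus L^r(\Lambda^+)
\]
is invertible and $\|L_\mu^{-1}\|\leq C$. Here $L^r_0$ consists of the functions of mean zero. Both $L_\mu$ and $L_\mu^{-1}$ are strongly continuous with respect to convergence of $\mu$ in measure. Moreover,
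\begin{equation}\label{dest}
\|da\|_{L^r}\leq C\|P_\mu da\|_{L^r}
\end{equation}
for every $1$-form $a$ on $S$ such that $a$ and $da$ are in $L^r$.
\end{lemma}

\begin{proof}
Since $b_1(S)=b_2(S)=0$, the operator $L_0$ is invertible for every exponent in $(1,\infty)$. Put $T\eta=d^-L_0^{-1}(0,\eta)$. By Stokes' theorem $T$ is an isometry of $L^2$. By the Riesz--Thorin theorem we can choose $r$ so that $k\|T\|_{L^r}<1$. Now $L_\mu L_0^{-1}=1\oplus(1-\mu T)$, and this is inverted by a Neumann series which converges uniformly in $\mu$. Each term of the series is strongly continuous. To obtain (\ref{dest}), replace $a$ by its coexact part.
\end{proof}

We fix this exponent $r$ for the rest of the paper.

\subsection{Strongly continuous families}

The following notions are essentially those of Segal \cite{Se}. A \emph{Banach bundle} over a first countable space is a locally trivial bundle of Banach spaces with strongly continuous transition functions. A \emph{morphism} is a fiberwise linear map which is strongly continuous, and hence locally bounded, in charts. A morphism is \emph{compact} if it takes every bounded sequence, lying over a convergent sequence in the base, to a sequence with a convergent subsequence. It is \emph{Fredholm} if it is locally invertible modulo compact morphisms.

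\begin{lemma}\label{open}
If a Fredholm morphism $T$ is invertible at $b_0$, then it is invertible near $b_0$, and its inverse is a morphism.
\end{lemma}

\begin{proof}
Let $Q$ be an inverse modulo compact morphisms. After adding a constant compact operator in a chart, we may assume that $Q_{b_0}=T_{b_0}^{-1}$. Then $TQ=1+Z$, where $Z$ is compact and $Z_{b_0}=0$. Suppose that $b_n\to b_0$, $\|x_n\|=1$ and $(1+Z_{b_n})x_n\to 0$. By compactness a subsequence of $(x_n)$ converges to a unit vector $x$, and $x=-Z_{b_0}x=0$, which is absurd. So $1+Z_b$ is uniformly bounded below near $b_0$. It has index zero, so it is invertible. The same applies to $QT$. Hence $T_b^{-1}$ exists and is locally bounded, and this implies that it is strongly continuous.
\end{proof}

By adjoining finitely many linear functionals, we see that surjectivity is an open condition for a Fredholm morphism, and that the kernel of a surjective one is a vector bundle. Thus the usual construction gives an index in the $K$-theory of any compact base: one adds a finite-dimensional space of sections to make the morphism surjective. If a compact Lie group acts, the Peter--Weyl theorem lets us choose this space to be invariant, and the index is equivariant. The index is natural, and it is unchanged by compact perturbations. By naturality, its characteristic classes with coefficients in a field are defined in singular cohomology even when the base is not compact.

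\begin{definition}
Let $f(b,x)$ be a map into a Banach space, where $b$ lies in $B$ and $x$ lies in a Banach space. We call $f$ \emph{fiberwise smooth} if it is continuous, it is smooth in $x$, and each derivative $D^i_xf$ is locally bounded. A \emph{fiberwise smooth manifold} over $B$ is a second countable Hausdorff space over $B$ with charts in $B\times\R^n$ whose transition functions are fiberwise smooth.
\end{definition}

Fiberwise smooth maps are closed under composition, and they include the strongly continuous families of affine maps. If $x$ lies in a finite-dimensional space, Taylor's formula shows that all the $D_x^if$ are continuous. Hence a fiberwise smooth manifold with a fiberwise smooth action of a compact Lie group has an invariant metric along the fibers. Its exponential map provides slices and equivariant tubular neighborhoods in the usual way.

\begin{lemma}\label{ift}
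Let $f$ be fiberwise smooth, with $f(b_0,x_0)=0$. Suppose that $b\mapsto D_xf(b,x_0)$ is a Fredholm morphism which is surjective at $b_0$. Then $f^{-1}(0)$ is a fiberwise smooth manifold near $(b_0,x_0)$, with vertical tangent bundle $\ker D_xf$.
\end{lemma}

\begin{proof}
Let $\ell$ be a linear projection onto $\ker D_xf(b_0,x_0)$. By Lemma \ref{open}, the operators $T_b=(D_xf(b,x_0),\ell)$ have uniformly bounded, strongly continuous inverses near $b_0$. By the bound on $D_x^2f$, the maps
\[
x\longmapsto x-T_b^{-1}\big(f(b,x),\,\ell(x)-y\big)
\]
are uniform contractions of a fixed ball about $x_0$, for $(b,y)$ near $(b_0,\ell(x_0))$. They are jointly continuous, so the fixed point is a continuous function of $(b,y)$. It is smooth in $y$, and differentiating the equation bounds its derivatives.
\end{proof}

\subsection{The configuration space $\cC$}

Let $F$ be a smooth Euclidean or Hermitian vector bundle over $S$. Using any smooth connection, we define
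\[
\Omega^0=W^{1,2r}(F),\qquad \Omega^1=\{a\in L^{2r}(\Lambda^1\otimes F): da\in L^r\},
\]
\[
\Omega^+_b=L^r(\Lambda^2\otimes F)/L^r(\Lambda^-_b\otimes F).
\]
These Banach spaces are preserved by bi-Lipschitz maps. In a chart, $P_{\mu_b}$ identifies $\Omega_b^+$ with $L^r(\Lambda^+\otimes F)$. Since $r>2$, the inclusions
\begin{equation}\label{sob}
W^{1,2r}\subset C^0,\qquad W^{1,r}\subset L^{2r},\qquad L^r\subset W^{-1,2r}
\end{equation}
are compact. Let $\Omega^0_*\subset\Omega^0$ consist of the sections which vanish at $0\in S$.

Put $G=SU(3)$, with Lie algebra $\fg$. Fix a smooth $SU(3)$ vector bundle $E$ over $S$ with $c_2(E)=1$, together with a frame at $0$. Let $\cA$ be the affine space of connections on $E$ modeled on $\Omega^1(\mathfrak{su}(E))$. Let $\cG$ be the group of gauge transformations of class $W^{1,2r}$, and let $\cG_*$ be the kernel of the evaluation $\cG\to G$ at $0$. Multiplication $\Omega^0\times\Omega^1\to\Omega^1$ and differentiation $\Omega^0\to\Omega^1$ are bounded, so $\cG$ acts smoothly on $\cA$. The curvature $F_A\in L^r$ is a smooth function of $A$.

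\begin{lemma}\label{slice}
\mbox{}
\begin{itemize}
\item[(i)] For $A\in\cA$ and any bundle $F$ associated with $E$, we have $\Omega^1=d_A\Omega^0\oplus\ker d_A^*$. On $\ker d_A^*$, the norm is equivalent to the $W^{1,r}$ norm.
\item[(ii)] The quotient $\cA/\cG_*$ is a Hausdorff Banach manifold with a smooth $G$-action, and $\cA\to\cA/\cG_*$ is a principal bundle.
\item[(iii)] Every $A\in\cA$ is gauge equivalent to a connection of class $W^{1,r}$.
\end{itemize}
\end{lemma}

\begin{proof}
By (\ref{sob}), the operator $d_A^*d_A:W^{1,2r}\to W^{-1,2r}$ is a compact perturbation of a smooth Laplacian, so it is Fredholm of index zero. Its kernel is the space of parallel sections. Its image is therefore the annihilator of that space, which contains $d_A^*\Omega^1$. This gives the direct sum. If $d_A^*a=0$, then $d^*a$ and $da$ are both in $L^r$, and the elliptic estimate completes the proof of (i).

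Suppose that $A_n$ and $g_nA_n$ converge. The formula for the action bounds $g_n$ in $W^{1,2r}$. So a subsequence converges uniformly, and then, by the same formula, in $W^{1,2r}$. Thus the action is proper. The subgroup $\cG_*$ acts freely, since parallel sections have constant length. By (i) the tangent spaces to its orbits are complemented, and (ii) follows.

For (iii), note that smooth connections are dense in $\cA$. By (i) and the implicit function theorem, a smooth connection $A'$ close to $A$ is gauge equivalent to $A+a$ with $d_A^*a=0$. Since $d_{A+a}^*a=d_A^*a$, it follows that $A$ is gauge equivalent to $A'+a'$ with $d_{A'}^*a'=0$. By (i), $a'$ is of class $W^{1,r}$.
\end{proof}

Near any $b_0$, a tame family $(\phi_b)$ lifts to a family of bundle maps of $E$ which preserve the frame. Indeed, choose a Lipschitz lift of $\phi_{b_0}$, and follow it by parallel transport for a smooth connection along the short geodesic from $\phi_{b_0}(x)$ to $\phi_b(x)$. By Lemma \ref{tame}, these lifts act on $\cA$ by a strongly continuous family of affine maps. The induced maps of $\cA/\cG_*$ do not depend on the lifts.

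Our atlas for $X$ therefore defines a fiber bundle
\[
\cC\longrightarrow B
\]
with fiber $\cA/\cG_*$, fiberwise smooth transition functions, and an action of $G$. The fiber has the weak homotopy type of a component of $\Omega^3SU(3)$. Since $\pi_4(SU(3))=0$, the space $\cC$ is simply connected. There is a universal $G$-equivariant bundle $\bE$ over $\cC\times_BX$. A subscript $0$ or $\infty$ on a bundle will denote its restriction along $s_0$ or $s_\infty$.

\subsection{Index classes}

Let $F$ be $\bE$ or $\mathfrak{su}(\bE)$. The spaces $\Omega^1/d_A\Omega^0_*$ and $\Omega^+_b$ form Banach bundles over $\cC$. Over a compact invariant set, we can split the projection $\Omega^1\to\Omega^1/d_A\Omega^0_*$ equivariantly, using Lemma \ref{slice}, a partition of unity, and averaging. Following the splitting by $d_A$, we obtain a morphism
\[
\cD_F:\Omega^1/d_A\Omega^0_*\longrightarrow\Omega^+_b.
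\]

\begin{lemma}\label{fred}
The morphism $\cD_F$ is Fredholm. A change of splitting changes it by a compact morphism, which vanishes wherever $P_{\mu_b}F_A=0$.
\end{lemma}

\begin{proof}
Two splittings differ by $d_AQ$, where $Q$ is a morphism with values in $\Omega_*^0$. The corresponding operators differ by $(P_{\mu_b}F_A)Q$. This is compact by (\ref{sob}), which proves the second assertion.

Now work in a chart, near a connection $A_1$. Write the bundle as the image of a smooth projection $\Pi$ in a trivial bundle. The family $d_{A_1}^*\oplus P_{\mu_b}d_A$, acting on $W^{1,r}$, differs from $\Pi L_{\mu_b}$ by terms of order zero. The commutator of $\Pi$ and $L_{\mu_b}$ also has order zero. These terms are compact morphisms by (\ref{sob}), so the family is Fredholm by Lemma \ref{linear}. Its first component is constant, so the restriction of $P_{\mu_b}d_A$ to $\ker d_{A_1}^*$ is Fredholm. Finally, by Lemma \ref{slice}, the sum of $\ker d_{A_1}^*$ and a suitable finite-dimensional space is a complement to $d_A\Omega^0_*$ for all $A$ near $A_1$.
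\end{proof}

We denote the index of $\cD_F$ by $I(F)$. We use the same notation for a parallel summand of $F$, over any part of $\cC$ where it is defined.

For a family of smooth connections over $B^{(4)}$, we have
\begin{equation}\label{smoothindex}
I(F)-F_0=\mathrm{ind}(d_A^*\oplus d_A^+).
\end{equation}
Indeed, by elliptic regularity we may compute the right side with the operator $\Omega^1\to W^{-1,2r}\oplus\Omega^+_b$. Modulo compact morphisms this operator is triangular. One diagonal entry is $\cD_F$. The other is $d_A^*d_A:\Omega^0_*\to W^{-1,2r}$, which has index $-F_0$.

\section{The moduli space of instantons}\label{sec3}

Let $\cM\subset\cC$ be the closed invariant subspace of pairs $(b,[A])$ such that $F_A$ takes values in $\Lambda_b^-$. In a chart, this is the equation $P_{\mu_b}F_A=0$. For any connection, put
\[
\nu_A=\frac{1}{8\pi^2}\tr(F_A\wedge F_A).
\]
This is an integrable $4$-form on $X_b$ with integral $1$. On $\cM$ we have $|F_A^+|\leq k|F_A^-|$ in a chart. So $\nu_A$ is then a probability measure, whose density is bounded below by a fixed positive multiple of $|F_A|^2$.

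\subsection{Compactness}

We use two theorems of Uhlenbeck \cite{Uh} for connections of class $W^{1,r}$; see also \cite{Weh}.

\begin{itemize}
\item[(U1)] On a small geodesic ball, a connection whose curvature is sufficiently small in $L^2$ has the form $d+a$ in some gauge of class $W^{2,r}$, where $d^*a=0$ and $\|a\|_{W^{1,2}}\leq C\|F_A\|_{L^2}$.
\item[(U2)] On a compact $4$-manifold, possibly with boundary, a sequence of connections with curvature bounded in $L^r$ has a subsequence which converges weakly in $W^{1,r}$ after gauge transformations of class $W^{2,r}$.
\end{itemize}

\begin{proposition}\label{compact}
Every sequence $(b_n,[A_n])$ in $\cM$ has a subsequence which converges in $\cC$, or a subsequence for which $\nu_{A_n}$ converges weakly on $X$ to a unit point mass.
\end{proposition}

\begin{proof}
We may assume that $b_n\to b$ within one chart, and that $\nu_{A_n}$ converges weakly to a probability measure $\nu$ on $S$. By Lemma \ref{slice} we may take each $A_n$ to be of class $W^{1,r}$. Write $\mu_n=\mu_{b_n}$ and $\mu=\mu_b$.

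\emph{Step 1.} We claim that there is an $\epsilon>0$ with the following property. Let $D\subset S$ be an open round ball and $D'\subset D$ a compact set. If a $W^{1,r}$ connection on $D$ satisfies $P_{\mu'}F_A=0$ with $\|\mu'\|_\infty\leq k$, and $\|F_A\|_{L^2(D)}\leq\epsilon$, then
\begin{equation}\label{eps}
\|F_A\|_{L^r(D')}\leq C(D,D')\,\|F_A\|_{L^2(D)}.
\end{equation}
The hypotheses are conformally invariant, so we may take $D$ to be a fixed ball on which (U1) holds. Let $\chi$ be a cutoff function in $D$ which equals $1$ near $D'$. In the gauge of (U1) we have $d^*a=0$ and $P_{\mu'}da=-P_{\mu'}(a\wedge a)$. Lemma \ref{linear} and the inequalities of H\"older and Sobolev give
\[
\|\chi a\|_{W^{1,r}}\leq C\|a\|_{L^4}\|\chi a\|_{W^{1,r}}+C_\chi\|a\|_{L^r}.
\]
Since $\|a\|_{L^4}\leq C\|F_A\|_{L^2}$, the first term on the right can be absorbed when $\epsilon$ is small. As $r<4$, this proves (\ref{eps}).

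\emph{Step 2.} Suppose that $\nu$ has no atoms. Then $S$ is covered by finitely many sets $D'$ to which (\ref{eps}) applies for all large $n$. So the curvatures are bounded in $L^r$. By (U2), we may assume after gauge transformations that $a_n=A_n-A$ tends to zero weakly in $W^{1,r}$, for some connection $A$. By (\ref{sob}), $a_n\to 0$ in $L^{2r}$.

The curvatures converge weakly in $L^r$, and $\mu_n\to\mu$ boundedly and in measure. Hence $P_\mu F_A=0$. It follows that
\[
P_{\mu_n}d_Aa_n=-P_{\mu_n}F_A-P_{\mu_n}(a_n\wedge a_n)
\]
tends to zero in $L^r$. Embed $\mathfrak{su}(E)$ in a trivial bundle and apply (\ref{dest}) to the components of $a_n$. This shows that $da_n\to 0$ in $L^r$, so $A_n\to A$ in $\cA$. Since $G=\cG/\cG_*$ is compact, a subsequence of the original sequence converges in $\cC$.

\emph{Step 3.} Suppose that $\nu$ has an atom of mass $\theta>0$. We show that $\theta$ is an integer, so that $\nu$ is a unit point mass. Use stereographic coordinates $y$ centered at the atom. Choose $\rho_n\to 0$ so slowly that the masses given by $\nu_{A_n}$ to the balls of radii $\rho_n/4$ and $4\rho_n$ both tend to $\theta$. Rescale by $1/\rho_n$. By (\ref{eps}), the curvatures now tend to zero in $L^r$ on the annulus $1/2\leq|y|\leq 2$.

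By (U2), a subsequence converges weakly on this annulus, after gauge transformations, to a flat connection. The limit is trivial because the annulus is simply connected. So there are trivializations in which $A_n=d+a_n$ with $a_n\to 0$ in $L^{2r}$. Then $da_n=F_{A_n}-a_n\wedge a_n$ tends to zero in $L^r$.

Multiply $a_n$ by a fixed cutoff function which is $1$ near the inner boundary and $0$ near the outer boundary. Extend by $A_n$ on the inside and by the trivial connection on the outside. The result is a connection on some $SU(3)$-bundle over $S$. Its second Chern number is an integer, and by the Chern--Weil formula it tends to $\theta$.
\end{proof}

\subsection{A finite-dimensional model}

Consider the subgroups
\[
H=\{\diag(t,t,t^{-2}):|t|=1\},\qquad U=\{\diag(g,\det g^{-1}):g\in U(2)\}
\]
of $G$. The group $U$ is the normalizer of $H$, and $U/H=SO(3)$.

The stabilizer of a point of $\cC$ is the group of parallel automorphisms of the connection. The eigenspaces of such an automorphism split $E$. Line bundles over $S$ are trivial and $c_2(E)\neq 0$, so $E$ is not a sum of three line bundles. Hence every stabilizer is either the center $\Z/3$ or a conjugate of $H$.

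Write $\cD=\cD_{\mathfrak{su}(\bE)}$. Along $\cM$, this is the fiberwise derivative of the section $F^+$ of the bundle $\Omega^+_b$ which is given by the curvature.

\begin{proposition}\label{model}
Let $K\subset\cM$ be compact and invariant. There are a representation $\bV=\fg^{\oplus n}$ with $n\geq 1$, an oriented fiberwise smooth $G$-manifold $\cT$ over $B$, and an equivariant embedding $(z,v):\cT\to\cC\times\bV$ over $B$, with the following properties.
\begin{itemize}
\item[(i)] The map $z$ identifies $v^{-1}(0)$ with an open neighborhood of $K$ in $\cM$.
\item[(ii)] Along $K$, the vertical tangent bundle of $\cT$ is the kernel of a surjective morphism $\cD-\sigma$, where $\sigma:\bV\to\Omega_b^+$ is equivariant. In particular it represents $I(\mathfrak{su}(\bE))+\bV$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1.} We first construct fiberwise smooth partitions of unity near $K$. Let $z_0\in K$, and let $K'$ be a small compact neighborhood of $z_0$ in $K$, contained in a chart. The frontier of $K'$ in $K$ is compact and misses $z_0$. So there is a function $\chi\geq 0$ in the chart which is positive at $z_0$ and vanishes near this frontier, and which is the product of a continuous function of $b$ and a smooth function of finitely many linear coordinates.

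The compact sets $K'\cap\operatorname{supp}\chi$ and $\overline{K-K'}$ are disjoint, so they have disjoint neighborhoods in $\cC$. Take $\chi$ on the first neighborhood, and take zero on the second and on the complement of $\operatorname{supp}\chi$ in the chart. This defines a fiberwise smooth bump function on a neighborhood of $K$. Finitely many such functions give a partition of unity.

\emph{Step 2.} At a point of $K$, the cokernel of $\cD$ is a finite-dimensional representation of the stabilizer. It is a quotient of a space of forms with values in $\mathfrak{su}(E)$, so each of its irreducible summands occurs in $\fg$. Hence, over the orbit of this point, there is an equivariant morphism from a sum of copies of $\fg$ to $\Omega^+_b$ which maps onto the cokernel.

Using Step 1, approximate this morphism along the orbit by a fiberwise smooth one defined near $K$, and average over $G$. By Lemma \ref{open}, the result maps onto the cokernel at all points of $K$ near the orbit. A finite direct sum of such morphisms gives an equivariant, fiberwise smooth $\sigma:\bV\to\Omega_b^+$, defined near $K$, such that $\cD-\sigma$ is surjective along $K$.

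\emph{Step 3.} By Lemmas \ref{ift} and \ref{fred}, the set
\[
\{(z,v): F^+(z)=\sigma(z)v\}
\]
is a fiberwise smooth manifold near $K\times\{0\}$. Let $\cT$ be a small invariant open neighborhood of $K\times\{0\}$ in this set. Then (i) and (ii) hold. The first Stiefel--Whitney class of $I(\mathfrak{su}(\bE))$ is defined on $\cC$, so it vanishes. The stable isomorphism in (ii) extends from $K$ to a neighborhood. So $\cT$ is orientable if it is chosen small enough.
\end{proof}

We identify $K$ with $K\times\{0\}\subset\cT$. As in Step 3, an identity in equivariant $K$-theory over $K$ or over $K^H$ persists on a neighborhood. We will shrink $\cT$ around $K$ without further comment, so that the resulting identities of characteristic classes hold on $\cT$ or on $\cT^H$.

The weights of $H$ on $\bV$ are $0$ and $\pm 3$. Therefore the stabilizers in $\cT$ are again either the center or conjugates of $H$. The points with stabilizer conjugate to $H$ form a closed submanifold
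\[
R=G\times_U\cT^H,
\]
and $U/H$ acts freely on $\cT^H$.

\section{The transfer $H^*(Y)\to H^*(B)$}\label{sec4}

In this section we prove the following result. For a map $\pi$ of oriented manifolds, $\pi_!$ denotes the Gysin homomorphism in cohomology with compact supports.

\begin{theorem}\label{transfer}
There are an oriented manifold $Y$, a map $\pi:Y\to B$, an integral class $\omega$ on $Y$ with compact support, and an oriented vector bundle $V$ of rank $4$ over $Y$, such that:
\begin{itemize}
\item[(i)] $\pi_!\omega=1$;
\item[(ii)] the oriented spherical fibrations of $V$ and $\pi^*\xi$ are equivalent.
\end{itemize}
\end{theorem}

Given this, we define the transfer by
\[
\tau(\alpha)=\pi_!(\alpha\,\omega).
\]
It is $H^*(B)$-linear, and $\tau\pi^*=\mathrm{Id}$ with any coefficients.

\subsection{The manifold $Y$ and the class $\omega$}

Choose an embedding $\iota$ of $X$ in the unit sphere of some $\R^N$. It identifies $X$ with a closed subset of $B\times\R^N$. Define the \emph{barycenter map}
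\[
m:\cC\longrightarrow B\times\R^N,\qquad m(b,[A])=\Big(b,\int_{X_b}\iota\,\nu_A\Big).
\]
It is continuous and $G$-invariant. On $\cM$ the measure $\nu_A$ is a probability measure without atoms, so its barycenter lies in the open unit ball. By Proposition \ref{compact}, $m$ restricts to a proper map $\cM\to(B\times\R^N)-X$.

Let $x\in H^4(X;\Z)$ be the class dual to $s_0$, and let
\[
u=\delta x\in H^5_c\big((B\times\R^N)-X;\Z\big).
\]
Choose a compact set $C$ disjoint from $X$, and a representative of $u$ supported in $C$.

Fix a point $b_0\in B^{(4)}$, so that $X_{b_0}$ is round. A point of $\cC$ is fixed by $H$ exactly when the connection has a parallel splitting into bundles of ranks two and one which is compatible with the frame. Over $\cC^H$ we therefore have a decomposition
\[
\bE=\bS\oplus\bL,
\]
and the fiber of $\cC^H\to B$ is the space of framed $U(2)$ connections with $c_2=1$. On $\cM^H$, the curvature of $\bL$ is an exact form in the kernel of $P_{\mu_b}$, so it vanishes by (\ref{dest}). Thus the frame extends to a parallel trivialization of $\bL$, and $\cD_{\bL}$ is invertible by Lemma \ref{linear}.

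It follows that $\cM^H_{b_0}/U$ is the classical moduli space of $SU(2)$ instantons of charge one on the round sphere. We recall its description from \cite{AHS} and \cite[\S 3.4]{DK}. It is an open $5$-ball, at each point of which the linearized equation is surjective. Attaching the unit point masses, with the topology of weak convergence of $\nu_A$, turns it into a closed ball with boundary $X_{b_0}$. Hence $m$ extends to this closed ball, and Stokes' theorem gives
\begin{equation}\label{one}
\big\langle m^*u,[\cM_{b_0}^H/U]\big\rangle=\pm\big\langle x,[X_{b_0}]\big\rangle=\pm1.
\end{equation}

Choose a compact ball in $\cM^H_{b_0}/U$ whose interior contains the preimage of $C$. Let $K\subset\cM$ be the union of the $G$-orbits which it represents and the compact set $\cM\cap m^{-1}(C)$. Apply Proposition \ref{model} to $K$, and define
\[
Y=\cT^H/U.
\]
The normal bundle of $\cT^H$ in $\cT$ has a complex structure for which $H$ acts with weight $3$. So $Y$ inherits an orientation from $\cT$. Since $\cC^H$ is connected, we can compute the dimension of the fibers of $\pi:Y\to B$ over $b_0$. It is $5+\dim\bV^H$.

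The function $v$ defines a section of the oriented vector bundle over $Y$ associated with $\bV^H$. Let $\omega$ be the product of $m^*u$ and the pull-back of the Thom class along this section. It is supported in the compact set $(\cM^H\cap m^{-1}(C))/U$.

\subsection{Proof of Theorem \ref{transfer}}

The class $\pi_!\omega$ has degree zero. As $\pi$ is a submersion and $B$ is connected, it is the integral of $\omega$ over the fiber $Y_{b_0}$. Over $b_0$, the $H$-fixed part of $\cD$ is surjective. So, by Proposition \ref{model}(ii), the section $v$ is transverse to zero in $Y_{b_0}$ along the ball chosen above. The integral is therefore $\pm1$ by (\ref{one}). Reversing the orientation of $\cT$ if necessary, we obtain (i).

For (ii), regard $\bS$ and $\bL$ as $SU(2)$-equivariant bundles over $\cT^H\times_BX$. The element $-1\in SU(2)$ acts trivially on the base and on $\bL$, and it acts by $-1$ on $\bS$. Thus $\bL$ descends to $Y\times_BX$. It is trivial along $s_0$, and the fibers of $X$ are $3$-connected, so it is trivial. Since $\det\bS=\bL^{-1}$, this makes $\bS$ an equivariant quaternionic line bundle. The real bundle
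\[
V=\Hom_{\mathbb{H}}(\bS_0,\bS_\infty)
\]
has rank $4$. The element $-1$ acts trivially on it, so it descends to $Y$.

There are fiberwise deformation retractions of $X-s_\infty$ onto $s_0$ and of $X-s_0$ onto $s_\infty$. They give equivariant isometries of $\bS$ with $\bS_0$ over the first set, and with $\bS_\infty$ over the second. Comparing them on the intersection, we obtain a fiberwise map
\[
Y\times_B\big(X-(s_0\cup s_\infty)\big)\longrightarrow S(V).
\]
Its source is the spherical fibration of $\pi^*\xi$. On each fiber, it is a clutching function for an $SU(2)$-bundle over $S^4$ with $c_2=1$, so it has degree $\pm1$. Hence it is a fiber homotopy equivalence, and we use it to orient $V$. \qed

\section{The relation between $p_1(V)$ and $p_1(\xi)$}\label{sec5}

In \S\S\ref{index4}--\ref{stokes}, cohomology has coefficients in $\F_p$ with $p\geq5$. The map $SU(2)\times H\to U$ is a double cover, so
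\[
H^*_U(\cT^H)=H^*_{SU(2)\times H}(\cT^H)=H^*(Y)[t].
\]
Here $t$ denotes the standard character of $H$, and also its first Chern class. We continue to regard $\bS$ as an $SU(2)$-equivariant bundle. Put
\[
w=I(\bS)-\bS_0,\qquad \gamma_0=c_2(\bS_0),\qquad\gamma_\infty=c_2(\bS_\infty).
\]
The classes $c_i(w)$, $\gamma_0$ and $\gamma_\infty$ are defined in $H^*_{SU(2)}(\cC^H)$, and we pull them back to $H^*(Y)$. Since $V\otimes\mathbb{C}=\bS_0\otimes\bS_\infty$, we have
\begin{equation}\label{p1V}
p_1(V)=-2(\gamma_0+\gamma_\infty).
\end{equation}

\subsection{The index bundle in degree four}\label{index4}

\begin{proposition}\label{c2}
The virtual bundle $w$ has rank zero, and $6\,c_2(w)=p_1(V)-\pi^*p_1(\xi)$.
\end{proposition}

\begin{proof}
Let $\mathcal{Y}$ be the Borel construction of $\cC^H$ with respect to $SU(2)$. We prove the formula on $\mathcal{Y}$, reading $p_1(V)$ as in (\ref{p1V}). There is a fibration $\mathcal{Y}\to B\times BSU(2)$. Its fiber is weakly equivalent to a component of $\Omega^3S^3$, whose first three homotopy groups are $\Z/2$, $\Z/2$ and $\Z/12$. By Convention \ref{conv}, the groups $\pi_i(\mathcal{Y})$ for $i\leq3$ are therefore finite of order prime to $p$. The Hurewicz theorem, applied to the universal cover, shows that a class in $H^4(\mathcal{Y})$ is zero if it vanishes on every map $S^4\to\mathcal{Y}$.

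Such a map can be deformed so that it lies over $B^{(4)}$, where $X$ is linear and its fibers are round. There it can be deformed further into the corresponding space of smooth connections, whose inclusion is a fiberwise weak equivalence. We are left with a linear $S^4$-bundle over $S^4$, and a rank two bundle $\bS$ on its total space with $c_1=0$. By (\ref{smoothindex}), $w$ is the index of $d^*\oplus d^+$ twisted by $\bS$. We may now compute rationally.

Let $e_v$ be the Euler class of the vertical tangent bundle. The first Pontryagin class of that bundle is the pull-back of $p_1=p_1(\xi)$. Put $\gamma=c_2(\bS)$, so that $\ch\bS=2-\gamma+\gamma^2/12$. The operator $d^*\oplus d^+$ is the adjoint of the Dirac operator twisted by the positive spinors. When $\bS$ is replaced by the trivial line bundle, its index is the constant $-1$. The index theorem for families \cite{AS} therefore gives
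\[
\ch w=-2-\int\Big(2+\frac{p_1}{6}+\frac{e_v}{2}+\cdots\Big)\Big(-\gamma+\frac{\gamma^2}{12}\Big),
\]
where $\int$ is integration over the fiber.

With $x$ dual to $s_0$ and $e=e(\xi)$, we have
\[
x^2=ex,\qquad e_v=2x-e,\qquad \gamma=x+\gamma_\infty,\qquad\gamma_0=e+\gamma_\infty.
\]
Hence $\int\gamma=1$ and $\int\gamma^2=\int\gamma e_v=\gamma_0+\gamma_\infty$. It follows that $w$ has rank $-2+2=0$, and that
\[
-c_2(w)=\ch_2w=\frac{p_1}{6}+\Big(\frac12-\frac16\Big)(\gamma_0+\gamma_\infty)=\frac{p_1(\xi)-p_1(V)}{6}.\qedhere
\]
\end{proof}

\subsection{The link of the reducible connections}\label{stokes}

Let $\cR\subset H^*(Y)$ be the subalgebra generated by $\pi^*H^*(B)$, $\gamma_0$, $\gamma_\infty$ and the Chern classes of $w$. Let $\cI\subset\cR$ be the ideal generated by the $c_i(w)$ with $i\geq1$. Both $\cR$ and $\cI$ are closed under the Steenrod operations. Our aim is the following result.

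\begin{proposition}\label{vanish}
The transfer $\tau$ vanishes on $\cI$.
\end{proposition}

We first check that the classes in question extend over the irreducible connections.

\begin{lemma}\label{extend}
The image of the restriction $H^*_G(\cT)\to H^*(Y)[t]$ contains $\cR[t]$.
\end{lemma}

\begin{proof}
The image is a subalgebra which contains $\pi^*H^*(B)$. Over $\cT^H\times_BX$ we have $\bE=(\bS\otimes t)\oplus t^{-2}$ as $SU(2)\times H$-bundles. Hence
\[
c_2(\bE)=c_2(\bS)-3t^2,\qquad c_3(\bE)=-2t\big(c_2(\bS)+t^2\big).
\]
The integral of $c_3(\bE)$ over the fibers of $X$ restricts to $-2t$, so $t$ is in the image. Restricting $c_2(\bE)$ to the two sections, we see that $\gamma_0$ and $\gamma_\infty$ are in the image.

Next consider the $G$-equivariant class $W=I(\bE)-\bE_0$. Over $K^H$ the morphism $\cD_{\bL}$ is invertible, so $W=w\otimes t-t^{-2}$ there. Thus the Chern classes of $w\otimes t$ are in the image. The class $c_i(w\otimes t)$ is the sum of $c_i(w)$ and a polynomial in $t$ and the lower Chern classes of $w$. By induction, every $c_i(w)$ is in the image.
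\end{proof}

\begin{proof}[Proof of Proposition \ref{vanish}]
Write $\bV=\bV^H\oplus\bV'$. Let $N$ be the normal bundle of $R$ in $\cT$, restricted to $\cT^H$. We give $N$ and $\bV'$ the complex structures for which $H$ acts with weight $3$, and we put $h=3t$.

\emph{Step 1.} The part of $\mathfrak{su}(\bE)$ on which $H$ acts non-trivially is $\Hom(\bL,\bS)$. Over $K^H$ the connection on $\bL$ is trivial. So, by Proposition \ref{model}(ii), the normal bundle of $\cT^H$ in $\cT$ represents $I(\bS)\otimes t^3+\bV'$ there. The directions tangent to the $G$-orbits contribute $\fg/\mathfrak{u}(2)=\bS_0\otimes t^3$. Hence
\[
N=w\otimes t^3+\bV'.
\]
The equivariant Euler classes of $N$ and $\bV'$ are monic polynomials in $h$ over $H^*(Y)$. Since $w$ has rank zero, we obtain
\begin{equation}\label{segre}
\frac{e(\bV')}{e(N)}=\sum_{i\geq0}s_i\,h^{-i},
\end{equation}
where the Segre classes $s_i\in H^{2i}(Y)$ are defined by $\sum s_i=c(w)^{-1}$.

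\emph{Step 2.} Remove from $\cT$ the interior of a closed invariant tubular neighborhood of $R$. The group $G/(\Z/3)$ acts freely on what remains. The quotient $M$ is an oriented manifold over $B$, and its boundary
\[
P=S(N)/U
\]
is a bundle of complex projective spaces over $Y$. We have $H^*(P)=H^*(Y)[h]/(e(N))$. Up to an overall sign, integration over the fibers of $P\to Y$ sends a polynomial $\beta(h)$ to the coefficient of $h^{-1}$ in $\beta(h)/e(N)$.

\emph{Step 3.} Let $\widetilde\omega\in H^*_G(\cT,\cT-K)$ be the product of $m^*u$ and the pull-back along $v$ of the equivariant Thom class of $\bV$. Its restriction to $\cT^H$ is $\omega\,e(\bV')$.

Fix $\alpha\in\cR$ and $i\geq1$. By Lemma \ref{extend}, there is a class $\widetilde\alpha\in H_G^*(\cT)$ which restricts to $\alpha h^{i-1}$. Since $p\neq3$, the product $\widetilde\alpha\,\widetilde\omega$ defines a class with compact support on $M$. By Stokes' theorem, its restriction to $P=\partial M$ has zero Gysin image in $H^*(B)$.

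The closed tubular neighborhood admits a proper equivariant deformation retraction onto $R$. So this restriction is $\alpha h^{i-1}\omega\,e(\bV')$. Integrating first over the fibers of $P\to Y$ and using (\ref{segre}), we find that
\[
\tau(\alpha s_i)=\pi_!(\alpha s_i\,\omega)=0.
\]
The classes $s_i$ with $i\geq1$ generate the ideal $\cI$, and the proposition follows.
\end{proof}

\subsection{Proof of the main theorem}\label{final}

For part (i), let $y$ be a class on $BSG(4)$ which vanishes on $BSO(4)$. It suffices to consider a pair $(B,\xi)$ as in Convention \ref{conv}. By Theorem \ref{transfer},
\[
y(\xi)=\tau\big(\pi^*y(\xi)\big)=\tau\big(y(V)\big)=0.
\]

We turn to part (ii). Cohomology with coefficients in a field is detected on finite complexes. So an identity in $H^*(BSPL(4);\F_p)$ holds as soon as it holds for every such pair $(B,\xi)$.

Suppose first that $p$ is $2$ or $3$. Then $j^*J^*$ is surjective. Indeed, $H^*(BSO(4);\F_2)$ is generated by Stiefel--Whitney classes, and $H^*(BSO(4);\F_3)$ is generated by $e$ and $q_1=p_1$. By part (i), $J^*$ factors through this surjection. The induced homomorphism $\lambda$ has the required properties.

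Now let $p\geq5$. Then $H^*(BSO(4);\F_p)=\F_p[p_1,e]$. We define the ring homomorphism $\lambda$ by sending $p_1$ and $e$ to the Pontryagin and Euler classes of the universal PL bundle. Clearly $j^*\lambda=\mathrm{Id}$. By Theorem \ref{transfer} we have $e(V)=\pi^*e(\xi)$, and by Proposition \ref{c2} we have $p_1(V)-\pi^*p_1(\xi)\in\cI$. Hence, for every $f\in\F_p[p_1,e]$,
\begin{equation}\label{cong}
f(V)-\pi^*\big((\lambda f)(\xi)\big)\in\cI.
\end{equation}
Proposition \ref{vanish} now gives
\begin{equation}\label{key}
\tau\big(f(V)\big)=(\lambda f)(\xi).
\end{equation}

Let $y\in H^*(BSG(4);\F_p)$, and take $f=j^*J^*y$. Then $f(V)=\pi^*y(\xi)$, so (\ref{key}) says that $y(\xi)=(\lambda j^*J^*y)(\xi)$. This proves that $\lambda j^*J^*=J^*$.

Finally, let $\theta$ be a Steenrod operation. Since $\cI$ is closed under $\theta$, (\ref{cong}) shows that $(\theta f)(V)-\pi^*\big((\theta\lambda f)(\xi)\big)$ lies in $\cI$. Apply $\tau$ and use (\ref{key}) for $\theta f$. The result is $(\lambda\theta f)(\xi)=(\theta\lambda f)(\xi)$, so $\lambda$ commutes with $\theta$. \qed

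\subsection{Comparison with topological bundles}

We close by proving the corollary. Fix $p\geq5$, and let $c\in H^2(BC_p;\Z)$ be the first Chern class of the standard character. We use the following results.

\begin{itemize}
\item[(a)] Let $\rho:C_p\to SO(4)$ be a representation with no trivial summand, and let $\ell\in H^4(BC_p;\Z)$ be arbitrary. Then there is a map $BC_p\to BSTop(4)$ with Euler class $e(\rho)$ and first Hirzebruch class $p_1/3=\ell$. This is part of the case $n=2$ of \cite[Proposition 2.2]{GRW}.
\item[(b)] The space $Top(4)/O(4)$ is $2$-connected, and its third homotopy group is $\Z/2$ \cite[\S 8.7]{FQ}.
\item[(c)] The space $Top(d)/PL(d)$ is contractible for $d\leq3$, and it is a $K(\Z/2,3)$ for $d\geq5$ \cite[Essay V, \S 5]{KS}.
\end{itemize}

Let $a$ be a quadratic non-residue modulo $p$. By (a), applied to the representation with weights $1$ and $a$, there is a topological $\R^4$-bundle $\zeta$ over $BC_p$ with
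\[
e=ac^2,\qquad p_1=2ac^2.
\]
We have $q_1e=P^1e=2ac^{p+1}$, so $q_1=2c^{p-1}$. On the other hand, $f_p(2e,e)=2e^{(p-1)/2}=-2c^{p-1}$. Thus the class $\kappa=q_1-f_p(p_1,e)$ satisfies
\[
\kappa(\zeta)=4c^{p-1}\neq0,\qquad (e\kappa)(\zeta)\neq0.
\]

By (b), restriction from $BSTop(4)$ to $BSO(4)$ is injective on $H^4(-;\F_p)$. So a homomorphism $\lambda$ for topological bundles would have to send $p_1$ and $e$ to the classes of the same names. It would then give $P^1e=e\,f_p(p_1,e)$, that is, $e\kappa=0$. This proves part (i).

The class $\kappa(\zeta)$ has degree $2p-2$, so it remains non-zero on the lens space $S^{2p-1}/C_p$. By (\ref{sample}), the restriction of $\zeta$ to the lens space has no PL structure. Its sum with a trivial line bundle has one by (c), since the lens space has no mod $2$ cohomology in degree $4$. This proves part (ii).

For $d\neq4$, part (iii) follows from (c) and the Thom isomorphism. Let $d=4$, and let $Q$ be the cofiber of $\MT PL(4)\to\MT Top(4)$. By (b) and the $3$-connectivity of $PL(4)/O(4)$, the space $Top(4)/PL(4)$ is $3$-connected after localization at $p$. Hence $Q_{(p)}$ is $0$-connected.

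Reversing the orientation changes the sign of $e\kappa$. So $e\kappa$ defines a non-zero class in $H^{2p-2}(\MT Top(4);\F_p)$, and by the main theorem this class vanishes on $\MT PL(4)$. It follows that $H^{2p-2}(Q;\F_p)\neq0$. By the Hurewicz theorem, $\pi_i(Q)_{(p)}\neq0$ for some $1\leq i\leq2p-2$. The map $\MT PL(4)\to\MT Top(4)$ therefore fails to be an isomorphism on $p$-local homotopy groups in degree $i$ or in degree $i-1$. Both degrees are non-negative, so the failure is visible after applying $\Omega^{\infty-1}$. \qed

\end{document}
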